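\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}

\title{A long code of polynomial length, and binary codes with good Schur powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an analogue of the long code whose length is polynomial in the number of codewords. It is invariant under translations of the labels, and its noise operator satisfies both Bonami's lemma and the Majority is Stablest theorem. The short code of Barak, Gopalan, H{\aa}stad, Meka, Raghavendra and Steurer has these properties with quasipolynomial length, and they asked for something shorter. The main ingredient is a family of curves over a finite field that carry many functions of degree far below the Drinfeld--Vl\u{a}du\c{t} barrier. The same curves give asymptotically good binary codes whose $d$-th Schur powers are asymptotically good, for every $d$.
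\end{abstract}

\maketitle

\section{Introduction}

Many applications of hypercontractivity in complexity theory pass through a single object, the \emph{long code}. Given a set $K$ of labels, it encodes $x\in K$ as the dictator $g\mapsto(-1)^{g(x)}$ on the cube $\F_2^K$. Two theorems about the cube make this encoding useful. The first is due to Bonami \cite{Bon}.

\begin{lem}[Bonami's lemma]\label{lem:bonami}
A real multilinear polynomial $F$ of degree at most $k$ in independent uniform signs satisfies $\|F\|_4\le 3^{k/2}\|F\|_2$.
\end{lem}

The second is the Majority is Stablest theorem of Mossel, O'Donnell and Oleszkiewicz \cite{MOO}, by which a bounded function that is more noise-stable than a Gaussian halfspace has an influential coordinate. These theorems can be applied because the symmetries of the labels act on the cube, so that a constraint between two labels becomes a test between two tables \cite{KKMO}. The price is the length of the code, which is exponential in $|K|$.

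Barak, Gopalan, H{\aa}stad, Meka, Raghavendra and Steurer \cite{BGH} reduced this price considerably. Their \emph{short code} takes $K=\F_2^m$ and keeps only those $g$ that are polynomials of degree at most $d$, where $d$ is a large constant. Both theorems survive, as does the action of the translations of $K$, and the length drops to $\exp(O(\log^d|K|))$. They used this code to build small-set expanders with many large eigenvalues, and gadgets for alphabet reduction. They asked whether a shorter code could serve the same purposes. Gopalan, Vadhan and Zhou \cite{GVZ} later related this question to locally testable codes of constant distance.

The degree-two version of the short code has had a remarkable history. Its expansion, established by Khot, Minzer and Safra \cite{KMS} (see also \cite{BKS}), completed the proof of the 2-2 Games conjecture with imperfect completeness. Ellis, Kindler and Lifshitz \cite{EKL} derived that expansion from an analogue of Bonami's lemma for global functions, and it is also an input to the recently announced proof of the Unique Games conjecture \cite{OAI}. None of these works shortens the code.

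In this paper we bring the length down to a polynomial in $|K|$. This is the best possible form of bound, since distinct dictators must be orthogonal. Our code keeps only a subspace $\Omega$ of the degree-$d$ polynomials, of dimension linear in $m$.

We need some notation. Let $\Omega\le\F_2^K$ be invariant under translations of $K$. For $x\in K$, write $\chi_x(g)=(-1)^{g(x)}$ for the corresponding dictator on $\Omega$. For a character $\chi$ of $\Omega$ and $a\in K$, put $\chi^a(g)=\chi(g(\cdot+a))$. Given a distribution $\cT$ on $\Omega$, define the \emph{weight} of $\chi$ by
\[
\wt(\chi)=2^d\Pr_{g\sim\cT}[\chi(g)=-1].
\]
The \emph{noise operator} $T_\rho$, for $0<\rho<1$, adds to its argument a Poisson number of independent samples from $\cT$, with mean $2^{d-1}\ln(1/\rho)$. Thus $T_\rho\chi=\rho^{\wt(\chi)}\chi$. Our main theorem says that the characters of small weight behave exactly like monomials of small degree on a cube.

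\begin{thm}\label{thm:main}
There are absolute constants $c,C,d_0>0$ such that the following holds for all $d\ge d_0$ and $m\ge1$. Let $K=\F_2^m$. There are a space $\Omega$ of polynomials of degree at most $d$ on $K$, containing the constants, and a distribution $\cT$ on $\Omega$, both invariant under translations, such that
\[
\dim\Omega\le 2^{Cd^3}m\qquad\text{and}\qquad \wt(\chi_x)=1\quad\forall x\in K.
\]
Moreover, there are a finite set $X\supseteq K$ on which $K$ acts freely, extending translation, a set $A(\chi)\subseteq X$ for each character $\chi$ of weight at most $c2^d$, and a random pair $(g,z)$, with $g$ uniform in $\Omega$ and $z\in\{\pm1\}^X$ a $2^d$-wise independent family of uniform signs, such that:
\begin{enumerate}
\item $\chi(g)=\prod_{y\in A(\chi)}z_y$;
\item $|A(\chi)|\le\wt(\chi)+C2^{-d}\wt(\chi)^2$;
\item $A(\chi_x)=\{x\}$ and $A(\chi^a)=A(\chi)+a$ for all $x,a\in K$.
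\end{enumerate}
\end{thm}

Bonami's lemma transfers to $\Omega$ at once. So, with a little more work, does Majority is Stablest. For $F:\Omega\to\mathbb{R}$ and $y\in X$, define
\[
\Inf_y^{\le w}[F]=\sum_{\chi:\ \wt(\chi)\le w,\ y\in A(\chi)}\hat F(\chi)^2 .
\]
Let $\Gamma_\rho(\mu)$ be the probability that two $\rho$-correlated standard Gaussians both lie in a given half-line of measure $\mu$.

\begin{thm}[Majority is Stablest at polynomial length]\label{thm:mis}
For all $0<\rho<1$ and $\gamma>0$ there are $w,\tau>0$ such that the following holds for all sufficiently large $d$ and all $m$. If $F:\Omega\to[0,1]$ satisfies $\Inf_y^{\le w}[F]\le\tau$ for all $y\in X$, then
\[
\langle F,T_\rho F\rangle\le\Gamma_\rho(\E F)+\gamma .
\]
\end{thm}

The set $X$ may be larger than $K$. This causes no difficulty in decoding: the action is free, so there is a map $X\to K$ that commutes with translations. In Section \ref{sec:app} we use this to obtain the Max-Cut gadget of \cite{KKMO} with polynomial blow-up, for unique games with translation constraints. We also obtain small-set expanders on $n$ vertices with $n^{\exp(-O(\log^3(1/\epsilon)))}$ eigenvalues at least $1-\epsilon$. The short code gives $\exp(\log^{\alpha}n)$ such eigenvalues, for some $\alpha=\alpha(\epsilon)<1$, and the upper bound of Arora, Barak and Steurer \cite{ABS} is $n^{O(\epsilon)}$.

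We stress that Theorem \ref{thm:main} does not settle the question in \cite{GVZ} on locally testable codes with logarithmic redundancy. That would require $X=K$, which we do not obtain.

The obstacle to Theorem \ref{thm:main} is a problem of independent interest. The \emph{$d$-th Schur power} $\mathcal{C}^{*d}$ of a linear code $\mathcal{C}$ is the span of the coordinatewise products of $d$ codewords. Over a field that is large in terms of $d$, algebraic geometry codes are asymptotically good and have asymptotically good $d$-th powers. Over $\F_2$, Randriambololona \cite{Ran} achieved this for $d=2$. To our knowledge, the case $d\ge3$ has remained open.

\begin{thm}\label{thm:schur}
For every $d\ge8$ there are arbitrarily long binary linear codes $\mathcal{C}$ of rate at least $2^{-O(d^3)}$ such that $\mathcal{C}^{*d}$ has relative distance at least $(1-2^{-d})2^{-d}$.
\end{thm}

A binary code satisfies $\mathcal{C}\subseteq\mathcal{C}^{*2}\subseteq\mathcal{C}^{*3}\subseteq\cdots$, so this covers every $d$. We prove it first, as it shows in the simplest way how our curves are used.

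\section{Warm up: binary codes with good Schur powers}

\subsection{The curves}
As usual, $L(D)$ denotes the Riemann--Roch space of a divisor $D$. The following theorem is proved in Section \ref{sec:curves}.

\begin{thm}\label{thm:curves}
Let $q$ be a power of $2$, let $r\ge2$ satisfy $2r<q-1$, and let $Q=q^r$. For each $e\ge1$ there are a smooth, projective, geometrically connected curve over $\F_Q$, a set $\cP$ of $N=N_e$ rational points on it, and an effective divisor $D$ with support disjoint from $\cP$, such that
\[
\deg D\le\frac{2rN}{q^{r-1}-1}\qquad\text{and}\qquad \dim L(D)\ge q^{-r(r+1)/2}N .
\]
Moreover, $N_1\le q^{r^2}$, $N_{e+1}\le q^{r^2}N_e$, and $N_e\to\infty$.
\end{thm}

Here $N/\deg D$ is about $Q^{1-1/r}/2r$. The Riemann--Roch theorem supplies functions only when $\deg D$ exceeds the genus, and the Drinfeld--Vl\u{a}du\c{t} bound then limits $N/\deg D$ to about $Q^{1/2}$. We need an exponent exceeding $1-1/d$.

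Until the end of Section \ref{sec:code}, fix $d\ge8$ and put
\[
q=4^d,\qquad r=3d,\qquad Q=q^r=2^n,\qquad n=6d^2,\qquad \Xi=2Q^{1-1/d}.
\]
Then $\deg D\le12dqN/Q$ and $\Xi=2Q/q^3$, so $4^d\,\Xi\deg D\le24d\,4^{-d}N\le2^{-d}N$. Hence:
\begin{equation}\label{eq:zeros}
\text{a nonzero element of $L(tD)$, with $t\le4^d\Xi$, has at most $2^{-d}N$ zeros in $\cP$.}
\end{equation}

\subsection{Proof of Theorem \ref{thm:schur}}
As in \cite{Ran}, we concatenate, and control the resulting Frobenius twists by a cyclic shift. Encode $x\in L(D)$ as
\[
\bigl(\Tr(\lambda x(P))\bigr)_{P\in\cP,\ \lambda\in\F_Q},
\]
where $\Tr$ is the trace to $\F_2$. This is injective by (\ref{eq:zeros}), so the rate is at least $q^{-r(r+1)/2}/Q=2^{-O(d^3)}$.

A word of the $d$-th power has the form
\[
W(P,\lambda)=\sum_i\prod_{j=1}^d\Tr(\lambda x_{ij}(P))
=\sum_{t\in(\mathbb{Z}/n)^d}\lambda^{2^{t_1}+\cdots+2^{t_d}}\sum_i\prod_{j=1}^d x_{ij}(P)^{2^{t_j}} .
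\]
For a residue $b$ modulo $Q-1$, let $c_b(P)$ be the total coefficient of those $t$ with $\sum_j2^{t_j}\equiv b$. Then $W(P,\cdot)$ vanishes identically if and only if all the $c_b(P)$ vanish. Suppose that $W\ne0$, and choose $b$ with $c_b$ not identically zero.

The cyclic binary expansion of $b$ is obtained from any contributing $t$ by at most $d-1$ carries. So $b$ has at most $d$ ones, and each $t_j$ lies at most $d-1$ places below one of them. Consequently some cyclic interval of $n/d-d=5d$ positions is avoided by every $t_j$ of every contributing $t$.

Raising $c_b$ to a suitable power of $2$ rotates this interval to the top. After this rotation, $\sum_j2^{t_j}\le d\,2^{n-5d}\le4^d\Xi$. By (\ref{eq:zeros}), $c_b(P)\neq0$ for at least $(1-2^{-d})N$ points $P$. For each of them, $W(P,\cdot)$ is a nonzero polynomial of degree at most $d$ on $\F_Q\cong\F_2^n$, so it has relative weight at least $2^{-d}$. \qed

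\section{Proof of Theorem \ref{thm:main}}\label{sec:code}

\subsection{The construction}
Take the first curve in Theorem \ref{thm:curves} for which $L(D)$ has at least $2^m$ elements, and identify $K$ with an $\F_2$-subspace of $L(D)$. Then $N\le2^{O(d^3)}m$. Let $E$ be the function field of the curve, and let $\overline E$ be an algebraic closure.

Let $J$ be the set of integers $0\le j<\Xi$ with at most $d$ ones in their binary expansion. Note that $J\supseteq\{0,1,\ldots,2^d\}$. For $y$ in any field of characteristic $2$, put
\[
\nu(y)=(y^j)_{j\in J},\qquad\text{where }0^0=1.
\]
By the Vandermonde determinant,
\begin{equation}\label{eq:vdm}
\text{the vectors $\nu(y)$ at any $2^d+1$ distinct points are linearly independent.}
\end{equation}

Let $\cS\subseteq E^J$ be the $\F_2$-span of $\nu(K)$, and let $\Omega=\mathrm{Hom}(\cS,\F_2)$. We view $g\in\Omega$ as the function $x\mapsto g(\nu(x))$ on $K$. This function has degree at most $d$, and the coordinate $j=0$ gives the constant function $1$. The characters of $\Omega$ correspond to the elements $s\in\cS$, with $\chi_x$ corresponding to $\nu(x)$. Since $s_j\in L(jD)$, and $|J|\le(n+1)^d$, we have
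\[
\dim\Omega\le n|J|(N+1)\le2^{O(d^3)}m .
\]
If $j\in J$, then $(y+a)^j$ involves only powers $y^{j'}$ with $j'\in J$. So for each $a\in K$ there is a linear map on $\overline E^J$ taking $\nu(y)$ to $\nu(y+a)$ for all $y$. It preserves $\cS$, and therefore $\Omega$ is invariant under translations.

The functions $\F_Q\to\F_Q$ of $\F_2$-degree at most $d$ are spanned by the monomials $v^j$, where $j<Q$ has at most $d$ binary ones. Each such $j$ has a cyclic run of at least $n/d-1$ zeros, and so has a rotation that lies in $J$. Rotation corresponds to squaring. It follows that, for $V\subseteq\F_Q$, the vector $\sum_{v\in V}\nu(v)$ determines the sums over $V$ of all Boolean polynomials of degree at most $d$, and is determined by them.

We can now define $\cT$. Choose a uniform $P\in\cP$ and a uniform affine $\F_2$-subspace $U\subseteq\F_Q$ of codimension $d$, and output the function
\[
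x\mapsto 1_U(x(P)).
\]
By the previous paragraph this function lies in $\Omega$. The distribution $\cT$ is invariant under translations, and $\wt(\chi_x)=1$.

\subsection{Characters of small weight}
For $s\in\cS$ and $P\in\cP$, the vector $s(P)$ is a sum of vectors $\nu(v)$ with $v\in\F_Q$. Let $V_P\subseteq\F_Q$ be a smallest set with
\[
s(P)=\sum_{v\in V_P}\nu(v).
\]
Given $P$ and $U$, the character takes the value $-1$ exactly when $|V_P\cap U|$ is odd. Also, $|V_P|$ is the Hamming distance from $1_{V_P}$ to the polynomials of degree at most $n-d-1$, as these form the dual of the polynomials of degree at most $d$.

We use the theorem of Bhattacharyya, Kopparty, Schoenebeck, Sudan and Zuckerman \cite{BKSSZ}. It gives an absolute constant $\epsilon_0>0$ with the following property: if a Boolean function on $\F_2^n$ has relative distance $\delta$ from the polynomials of degree at most $t$, then its sum over a random affine subspace of dimension $t+1$ is odd with probability at least $\min(2^t\delta,\epsilon_0)$. We may assume that $\epsilon_0\le1/8$. In our setting this reads
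\begin{equation}\label{eq:bkssz}
\Pr_U\bigl[|V_P\cap U|\text{ is odd}\bigr]\ge\min\bigl(2^{-d-1}|V_P|,\epsilon_0\bigr).
\end{equation}

The next lemma glues the sets $V_P$ together. Its proof is the usual decoding of BCH codes, carried out over the function field.

\begin{lem}\label{lem:glue}
Let $s\in\cS$ have weight $w\le\epsilon_02^d/8$. Then there is a set $A\subseteq\overline E$ with
\[
s=\sum_{y\in A}\nu(y),\qquad |A|\le2^d/8,\qquad |A|\le w+O(2^{-d}w^2).
\]
\end{lem}

\begin{proof}
Put $R=\lfloor\epsilon_02^d\rfloor$, and call $P$ \emph{good} if $|V_P|\le R$. By (\ref{eq:bkssz}), the fraction of points that are not good is at most $2w/(\epsilon_02^d)\le1/4$.

Consider the Hankel matrix $H=(s_{i+j})_{0\le i,j\le R}$, and let $k$ be its rank over $E$. At a good point we have $H(P)_{ij}=\sum_{v\in V_P}v^{i+j}$. So $H(P)$ has rank $|V_P|$, and its leading minor of that size is the square of a Vandermonde determinant.

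Every minor of $H$ lies in $L(4^dD)$. By (\ref{eq:zeros}), some good point has $|V_P|=k$. Hence $k\le R$, and the leading $k\times k$ minor $\Delta$ of $H$ is nonzero. (If $k=0$, then $\Delta=1$.) Let $\cP'$ be the set of good points at which $\Delta$ does not vanish. Then
\begin{equation}\label{eq:pprime}
\frac{|\cP'|}{N}\ge1-\frac{2w}{\epsilon_02^d}-2^{-d}\ge\frac12 ,
\end{equation}
and $|V_P|=k$ for all $P\in\cP'$.

Let $\Lambda(Z)=\sum_{i\le k}\Lambda_iZ^i\in E[Z]$ be the monic polynomial of degree $k$ defined by the equations
\[
\sum_{i\le k}\Lambda_is_{i+j}=0\qquad(0\le j<k).
\]
By Cramer's rule, $\Delta$ and all the $\Delta\Lambda_i$ lie in $L(k^2D)$. At $P\in\cP'$ the specialised equations have the unique solution $\prod_{v\in V_P}(Z-v)$, so this is the reduction of $\Lambda$ at $P$. In particular, $\Lambda$ has $k$ distinct roots. Let $A$ be the set of these roots.

Fix $j\in J$. The power sum $p_j=\sum_{y\in A}y^j$ is an integer polynomial of total degree at most $j$ in the $\Lambda_i$. Therefore
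\[
\Delta^j(p_j-s_j)\in L(4^djD).
\]
At every $P\in\cP'$ we have $p_j(P)=\sum_{v\in V_P}v^j=s_j(P)$. By (\ref{eq:zeros}) and (\ref{eq:pprime}), $p_j=s_j$. Thus $s=\sum_{y\in A}\nu(y)$.

It remains to bound $k$. Two distinct points both lie in $U$ with probability at most $2^{-2d}$. So for $P\in\cP'$, the probability that $|V_P\cap U|=1$ is at least $k2^{-d}-k^22^{-2d}$. Hence
\[
w\ge k(1-k2^{-d})\,|\cP'|/N .
\]
Since $k\le2^d/8$, this first gives $k\le3w$. Substituting (\ref{eq:pprime}) then gives $k\le w+O(2^{-d}w^2)$.
\end{proof}

\subsection{Finishing the proof}
Take $c=\epsilon_0/8$, and take $d_0\ge8$ with $c2^{d_0}\ge1$. For a character $\chi$ of weight at most $c2^d$, let $A(\chi)$ be the set given by Lemma \ref{lem:glue}. This gives (2). By (\ref{eq:vdm}), $A(\chi)$ is the only set of size at most $2^{d-1}$ representing $\chi$. As translations preserve weight, (3) follows.

Let $X\subseteq\overline E$ be the union of the sets $A(\chi)$. It is finite, it contains $K$, and $K$ acts freely on it by translation. Choose a uniform $\F_2$-linear functional $g^+$ on the $\F_2$-span of $\nu(X)$. Let $g$ be its restriction to $\cS$, and put $z_y=(-1)^{g^+(\nu(y))}$. Then $g$ is uniform in $\Omega$, the signs $z_y$ are $2^d$-wise independent by (\ref{eq:vdm}), and (1) holds by Lemma \ref{lem:glue}. \qed

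\section{Curves with many functions of small degree}\label{sec:curves}

\subsection{Overview of the proof of Theorem \ref{thm:curves}}
Our curves parametrise torsion points of Drinfeld modules of rank $r$ in which all but one of the middle coefficients vanish. Such curves, and the splitting of their supersingular points, are familiar from the work of Bassa, Beelen, Garcia and Stichtenoth \cite{BBGS} and of Gekeler \cite{Gek}.

What we add is a supply of functions of very small degree. We find them on the full $r$-dimensional family, as modular forms of weight $2r$, and then show that restriction to the curve loses none of them. Reciprocals of torsion points serve as forms of weight one, as in the work of Pink and Schieder \cite{PS}. To produce many forms we iterate the Cartier operator, a device from proofs of global generation in positive characteristic (see \cite{Sch}). No result on modular forms is assumed below.

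\subsection{A graded ring}
Let $k$ be an algebraic closure of $\F_Q$. Grade $R=k[g_1,\ldots,g_r]$ by $\deg g_i=q^i-1$, and put
\[
\varphi(u)=u+g_1u^q+\cdots+g_ru^{q^r}.
\]
This polynomial is $\F_q$-linear, and it is homogeneous if $u$ is given degree $-1$. Where $g_r\ne0$, the $e$-th iterate $\varphi^e$ is separable. Its roots form a free module of rank $r$ over $\F_q[T]/(T^e)$, with $T$ acting as $\varphi$.

The ordered bases of this module form a $\mathrm{GL}_r(\F_q[T]/(T^e))$-torsor over $R[1/g_r]$, defined over $\F_q$. Take its quotient by the central subgroup $Z$ generated by the scalar $1+T$. Note that $|Z|<2e$. The coordinate ring $B^\circ$ of the quotient is a graded finite \'etale $R[1/g_r]$-algebra, whose rank we denote by $n_e$.

Let $B$ be the integral closure of $R$ in $B^\circ$. It is a finite product of normal domains, it is finite over $R$, and it is graded in non-negative degrees. We write $B_t$ for its part of degree $t$.

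The group $Z$ acts trivially on the roots of $\varphi$ itself. So the $Q-1$ nonzero roots $u$ of $\varphi$ are elements of $B^\circ$, and
\[
\prod_{u\ne0}(Y-1/u)=Y^{Q-1}+g_1Y^{Q-q}+\cdots+g_r .
\]
Hence the elements $1/u$ lie in $B_1$, and they generate a $k$-algebra containing $R$. By graded Noether normalisation, there are $x_1,\ldots,x_r\in B_1$ such that $B$ is finite and torsion-free over the polynomial ring $k[x]=k[x_1,\ldots,x_r]$. Computing the pole of the Hilbert series of $B$ at $1$, first over $R$ and then over $k[x]$, gives
\begin{equation}\label{eq:rank}
\mathrm{rank}_{k[x]}B=\frac{n_e}{\prod_{i=1}^r(q^i-1)}\ge q^{-r(r+1)/2}\,n_e .
\end{equation}

Let $h\in B$ be the product of the elements $1/u$, with one $u$ taken from each $\F_q$-line of roots of $\varphi$. Then $h^{q-1}=g_r$. Writing $W=\sum_{i=1}^r(q^i-1)$, we have
\[
\deg h^q=q+q^2+\cdots+q^r=W+r .
\]

\subsection{Many forms of degree $2r$}
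Let $L$ be the total ring of fractions of $B$, and let $\Tr$ now denote the trace from $L$ to $k(g_1,\ldots,g_r)$. Consider the inverse different
\[
M=\{f\in L:\ \Tr(fB)\subseteq R\}.
\]
It is a finitely generated graded $B$-module, of the same rank as $B$ over $k[x]$.

\begin{lem}\label{lem:diff}
We have $h^qM\subseteq B$.
\end{lem}

\begin{proof}
As $B$ is normal, it suffices to check this at primes of height one. At those not containing $g_r$, the ring $B$ is \'etale over $R$, so $M$ and $B$ agree there.

For the others, pass to the completed strict henselisation of $R$ at $(g_r)$, with valuation $v(g_r)=1$. Here $g_{r-1}$ is a unit. Each field factor of $L$ over this ring embeds in the splitting field of $\varphi^e$, and its inverse different is contained in that of the splitting field. By Lemma \ref{lem:local} in the Appendix, elements of $M$ therefore have valuation at least $-q/(q-1)$. Since $v(h^q)=q/(q-1)$, the lemma follows.
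\end{proof}

\begin{lem}\label{lem:many}
We have $\dim_kB_{2r}\ge q^{-r(r+1)/2}\,n_e$.
\end{lem}

\begin{proof}
Since $L$ is separable over $k(g_1,\ldots,g_r)$, each $f\in L$ can be written uniquely as
\[
f=\sum_{\alpha\in\{0,1\}^r}f_\alpha^2\,g^\alpha\qquad(f_\alpha\in L).
\]
Define the Cartier operator by $\mathsf{C}(f)=f_{(1,\ldots,1)}$. It is additive and surjective, it satisfies $\mathsf{C}(b^2f)=b\,\mathsf{C}(f)$, and it preserves $R$. It also commutes with the trace, because $\Tr(f_\alpha^2)=\Tr(f_\alpha)^2$. For $f\in M$ and $b\in B$ we thus have
\[
\Tr(b\,\mathsf{C}(f))=\mathsf{C}(\Tr(b^2f))\in R .
\]
So $\mathsf{C}(M)\subseteq M$. Furthermore, if $f$ is homogeneous of degree $t-W$, then $\mathsf{C}(f)$ is either zero or homogeneous of degree $t/2-W$.

For each $j$, the set $\mathsf{C}^j(M)$ is a $B$-submodule of $M$, and it has full rank. Indeed, any element of $L$ equals $\mathsf{C}^j(f)$ for some $f\in L$. Choosing $0\ne a\in R$ with $a^{2^j}f\in M$, we get $a\,\mathsf{C}^j(f)\in\mathsf{C}^j(M)$.

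Let $m_1,m_2,\ldots$ be finitely many homogeneous generators of $M$ over $k[x]$, all of degree at most $t_0-W$. Since $k$ is perfect, $\mathsf{C}^j(M)$ is generated over $k[x]$ by the elements $\mathsf{C}^j(x^\beta m_i)$ with $0\le\beta_1,\ldots,\beta_r<2^j$. These have degree at most
\[
\frac{r(2^j-1)+t_0}{2^j}-W .
\]
Degrees are integers, so for large $j$ they are at most $r-W$.

Hence $M$ contains $\mathrm{rank}_{k[x]}B$ homogeneous elements of degree at most $r-W$ that are independent over $k[x]$. Multiply them by powers of $x_1$ to make their degrees exactly $r-W$, and then multiply by $h^q$. By Lemma \ref{lem:diff}, we obtain that many linearly independent elements of $B_{2r}$. Now apply (\ref{eq:rank}).
\end{proof}

\subsection{Restricting to a curve}
Let $Y^\circ$ be the affine curve cut out of $\mathrm{Spec}\,B^\circ$ by
\[
g_1=\cdots=g_{r-2}=0,\qquad g_r=1 .
\]
It is an \'etale cover, of degree $n_e$, of the affine line with coordinate $g=g_{r-1}$.

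\begin{lem}\label{lem:restrict}
Restriction to $Y^\circ$ is injective on $B_{2r}$. At each point above $g=\infty$, the pole order of a restricted element is at most $2r/(q^{r-1}-1)$ times that of $g$.
\end{lem}

\begin{proof}
For $1\le i\le r-1$, put $B^{\circ(i)}=B^\circ/(g_1,\ldots,g_{i-1})$, and let $B^{(i)}$ be the integral closure of $k[g_i,\ldots,g_r]$ in $B^{\circ(i)}$. It is graded in non-negative degrees. An element of $B^{\circ(i)}$ lies in $B^{(i)}$ if and only if it has non-negative valuation at every place above $(g_r)$.

For $i\le r-2$, reduction modulo $g_i$ maps $B^{(i)}$ to $B^{(i+1)}$. Suppose that $f\in B^{(i)}_{2r}$ is in the kernel, so that $f=g_if'$ with $f'\in B^{\circ(i)}$. As $g_i$ is a unit at the places above $(g_r)$, we have $f'\in B^{(i)}$. But $f'$ has degree $2r-(q^i-1)<0$, so $f'=0$. Thus $B_{2r}$ embeds in $B^{(r-1)}_{2r}$.

Setting $g_r=1$ is injective on homogeneous elements of a given degree, since every point with $g_r\ne0$ can be rescaled to one with $g_r=1$. This proves the first claim.

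An element of $B^{(r-1)}_{2r}$ satisfies a monic equation whose $j$-th coefficient is homogeneous of degree $2rj$ in $k[g_{r-1},g_r]$. That coefficient has degree at most $2rj/(q^{r-1}-1)$ in $g$. This proves the second claim.
\end{proof}

\subsection{Finishing the proof of Theorem \ref{thm:curves}}
At $g=0$ we have $\varphi(u)=u+u^Q$. So the Frobenius map $u\mapsto u^Q$ acts on the roots of $\varphi^e$ as the scalar $1+T$. Since we have divided by $Z$, every point of $Y^\circ$ above $g=0$ is $\F_Q$-rational. Each geometric component of $Y^\circ$ contains such a point, and so is defined over $\F_Q$. The components are permuted transitively by the group of the torsor.

Let $Y$ be the smooth projective model of one component, and let $N$ be its degree over the $g$-line. Let $\cP$ be its $N$ points above $g=0$, and put
\[
D=\Bigl\lfloor\frac{2r}{q^{r-1}-1}\,(g)_\infty\Bigr\rfloor ,
\]
where $(g)_\infty$ is the divisor of poles of $g$. Then $\deg D\le2rN/(q^{r-1}-1)$. There are $n_e/N$ components, so Lemmas \ref{lem:many} and \ref{lem:restrict} give
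\[
\frac{n_e}{N}\dim L(D)\ge q^{-r(r+1)/2}\,n_e .
\]
The dimension of $L(D)$ is the same over $k$ and over $\F_Q$, so this is the required bound.

The group of the torsor has order at most $q^{r^2}$ when $e=1$. The kernel of the map from level $e+1$ to level $e$ also has order at most $q^{r^2}$. This gives the upper bounds on $N_1$ and $N_{e+1}$.

Finally, work at $g=\infty$, with $v(g)=-1$. Rescale $u$ by an element $u_0$ with $u_0^{q^{r-1}-1}=1/g$. Then $\varphi$ becomes
\[
u+u^{q^{r-1}}+u_0^{Q-1}u^Q .
\]
Both $v(u_0)$ and $v(u_0^{Q-1})$ are ratios of odd integers. By Lemma \ref{lem:local}, some root of $\varphi^e$ has a valuation whose denominator is divisible by $q^{(r-1)e}$. The splitting field of $\varphi^e$ over $k(g)$ has degree at most $|Z|N_e$. Hence $N_e\ge q^{(r-1)e}/2e\to\infty$. \qed

\section{Applications of Theorem \ref{thm:main}}\label{sec:app}

Let $F:\Omega\to\mathbb{R}$ be supported on characters of weight at most $w\le c2^d$. Define a multilinear polynomial on $\{\pm1\}^X$ by
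\[
\tilde F(z)=\sum_\chi\hat F(\chi)\prod_{y\in A(\chi)}z_y .
\]
By (1) of Theorem \ref{thm:main}, distinct characters give distinct monomials, and $F(g)=\tilde F(z)$ for the random pair $(g,z)$. If $w\ge1$ and $2^d$ is a sufficiently large multiple of $w^2$, then (2) shows that $\tilde F$ has degree at most $w+1\le2^d/4$. Its fourth moment is then the same under $z$ as under the uniform distribution, so Lemma \ref{lem:bonami} gives
\begin{equation}\label{eq:ourbonami}
\|F\|_4\le3^{(w+1)/2}\|F\|_2 .
\end{equation}

\subsection{Small-set expansion}
\begin{cor}
For every $0<\epsilon\le1/2$ there are weighted Cayley graphs on arbitrarily large numbers $n$ of vertices with the following properties. At least $n^{\exp(-O(\log^3(1/\epsilon)))}$ eigenvalues of the random walk are at least $1-\epsilon$. From any set of measure at most $\exp(-O(\epsilon^{-1}\log(1/\epsilon)))$, one step of the walk leaves the set with probability at least $1-\epsilon$.
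\end{cor}

\begin{proof}
Take $w=\lceil\epsilon^{-1}\ln(2/\epsilon)\rceil$, and take $d=O(\log(1/\epsilon))$ large enough for (\ref{eq:ourbonami}). Use the walk $T_{1-\epsilon}$ on $\Omega$. The $2^m$ dictators have eigenvalue $1-\epsilon$, and $2^m\ge|\Omega|^{2^{-Cd^3}}$.

Let $S\subseteq\Omega$ have measure $\mu$, and let $F$ be the part of $1_S$ of weight at most $w$. H\"older's inequality gives $\|F\|_2^2=\langle F,1_S\rangle\le\|F\|_4\,\mu^{3/4}$. So $\|F\|_2^2\le3^{w+1}\mu^{3/2}$ by (\ref{eq:ourbonami}), and
\[
\langle1_S,T_{1-\epsilon}1_S\rangle\le(1-\epsilon)^w\mu+3^{w+1}\mu^{3/2}.
\]
This is at most $\epsilon\mu$ whenever $\mu\le\epsilon^29^{-w-1}/4$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mis}}
We follow the outline of \cite{BGH}, using two published results. Write $\mathrm{Stab}_\rho$ for noise stability on the cube.
\begin{itemize}
\item \cite{MOO}: For $0<\rho<1$ and $\xi>0$ there is $\tau>0$ such that every $[0,1]$-valued function $H$ on a cube, with all influences at most $\tau$, has $\mathrm{Stab}_\rho(H)\le\Gamma_\rho(\E H)+\xi$.
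\item \cite{Kane}, in the case of Bernoulli variables: For all $k$ and $\xi>0$ there is $\ell$ such that, for every real polynomial $p$ of degree at most $k$ in any number of signs, $\Pr[p>0]$ changes by at most $\xi$ when independent uniform signs are replaced by $\ell$-wise independent ones.
\end{itemize}

Let $0<\xi<1$ be small in terms of $\rho$ and $\gamma$, and take the corresponding $\tau$. Choose $\beta>0$ with $\rho^t(1-(1-\beta)^{2t})\le\xi$ for all $t\ge0$. Then choose $w\ge1$ with $\rho^w\le\xi$ and $(1-\beta)^w\le\xi$. Let $G$ be the part of $T_{1-\beta}F$ of weight at most $w$.

For large $d$ we have $|A(\chi)|\le\wt(\chi)+\xi$ whenever $\wt(\chi)\le w$. Therefore
\begin{equation}\label{eq:stab}
\langle F,T_\rho F\rangle\le\sum_\chi\rho^{\wt(\chi)}\hat G(\chi)^2+2\xi\le\rho^{-\xi}\,\mathrm{Stab}_\rho(\tilde G)+2\xi .
\end{equation}

Let $\zeta(t)$ be the squared distance from $t$ to $[0,1]$. The function $T_{1-\beta}F$ takes values in $[0,1]$, and it is within $\xi$ of $G$ in $L^2$. So $\E\,\zeta(G)\le\xi^2$. Now
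\[
\E\,\zeta(G)=\int_0^\infty2t\bigl(\Pr[G>1+t]+\Pr[G<-t]\bigr)\,dt ,
\]
and the same formula holds for $\tilde G$ under uniform signs. By \cite{Kane}, the corresponding probabilities differ by an amount that tends to $0$ as $d\to\infty$, uniformly in $m$, $F$ and $t$. By the fourth moment bounds, all of them are at most $9^{w+1}t^{-4}$. Hence $\E\,\zeta(\tilde G)\le4\xi^2$ for large $d$.

Let $H$ be the truncation of $\tilde G$ to $[0,1]$. Then $\|H-\tilde G\|_2\le2\xi$, so
\[
|\E H-\E F|\le2\xi\qquad\text{and}\qquad|\mathrm{Stab}_\rho(H)-\mathrm{Stab}_\rho(\tilde G)|\le4\xi .
\]
Truncation does not increase influences, and the influence of $y$ on $\tilde G$ is at most $\Inf_y^{\le w}[F]\le\tau$. Since $\Gamma_\rho$ is $2$-Lipschitz, \cite{MOO} gives $\mathrm{Stab}_\rho(\tilde G)\le\Gamma_\rho(\E F)+9\xi$. Together with (\ref{eq:stab}), this proves the theorem. \qed

\subsection{Alphabet reduction with polynomial blow-up}
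A \emph{translation game} over $K$ is a bipartite graph on $U\cup V$, regular on the side $U$, with a constraint $\ell(v)=\ell(u)+c_{uv}$ on each edge, where $c_{uv}\in K$. Its value is the largest fraction of constraints satisfied by a labelling $\ell:U\cup V\to K$.

\begin{cor}
For all $0<\rho<1$ and $\gamma>0$ there are $C',\eta>0$ such that the following holds. For each $m$ there is a gadget that replaces every vertex of $V$, in a translation game over $\F_2^m$, by at most $2^{C'm}$ vertices, and yields a weighted graph with these properties. If the game has value at least $1-\eta$, then the maximum cut is at least $(1+\rho)/2-\gamma$. If the game has value at most $\eta$, then the maximum cut is at most $\arccos(-\rho)/\pi+\gamma$.
\end{cor}

\begin{proof}
We run the reduction of \cite{KKMO} on the vertex set $V\times\Omega$, with $d$ a large constant. Choose $u\in U$ and two independent neighbours $v,v'$. Choose $g\in\Omega$ uniformly, take a $T_\rho$-step from $g$, and add the constant function $1$, obtaining $g'$. Join $(v,g(\cdot+c_{uv}))$ to $(v',g'(\cdot+c_{uv'}))$.

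If $\ell$ has value at least $1-\eta$, then the cut $(v,g)\mapsto g(\ell(v))$ has weight at least $(1-2\eta)(1+\rho)/2$.

Conversely, describe a cut by functions $F_v:\Omega\to\{\pm1\}$, and put
\[
F_u(g)=\E_v\,F_v(g(\cdot+c_{uv})).
\]
Let $O_u$ be the part of $F_u$ that is odd under $g\mapsto g+1$. The weight of the cut is at most $\frac12+\frac12\E_u\langle O_u,T_\rho O_u\rangle$. Suppose that it exceeds $\arccos(-\rho)/\pi+\gamma$. Then, for at least a $\gamma/2$ fraction of the vertices $u$,
\[
\langle O_u,T_\rho O_u\rangle>\tfrac2\pi\arcsin\rho+\gamma .
\]
For each such $u$, apply Theorem \ref{thm:mis} to $(1+O_u)/2$, with $\gamma/4$ in place of $\gamma$. As $\Gamma_\rho(1/2)=\frac14+\frac1{2\pi}\arcsin\rho$, we obtain $y_u\in X$ with $\Inf_{y_u}^{\le w}[F_u]>\tau$.

By convexity and (3) of Theorem \ref{thm:main}, at least a $\tau/2$ fraction of the neighbours $v$ of $u$ have $\Inf^{\le w}_{y_u+c_{uv}}[F_v]\ge\tau/2$. Each $F_v$ has at most $2(w+1)/\tau$ elements of influence at least $\tau/2$. Let $y_v$ be a random one of them, if there are any.

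Fix a map $\pi:X\to K$ that commutes with translations, and label each vertex by the image under $\pi$ of its chosen element. In expectation, this satisfies at least a $\gamma\tau^2/(8(w+1))$ fraction of the constraints. So it suffices to take $\eta$ smaller than this number and smaller than $\gamma/2$.
\end{proof}

\appendix
\section{A technical fact about torsion points}

\begin{lem}\label{lem:local}
Let $\mathcal{O}\supseteq\F_q$ be a complete discrete valuation ring with separably closed residue field, and let $r\ge2$. Let $\varphi(u)=u+g_1u^q+\cdots+g_ru^{q^r}$, where $g_i\in\mathcal{O}$, $g_{r-1}$ is a unit, and $0<v(g_r)=\sigma<\infty$. Put $S=q^{(r-1)e}$. Then $\varphi^e$ has a root of valuation $-\sigma/((q-1)S)$. Moreover, every element of the inverse different of its splitting field has valuation at least $-q\sigma/(q-1)$.
\end{lem}

\begin{proof}
Let $V$ be the module of roots of $\varphi^e$, and let $V_0$ be the submodule of integral roots. The reduction of $\varphi^e$ is separable of degree $S$. By Hensel's lemma, $V_0\subseteq\mathcal{O}$, $|V_0|=S$, and the nonzero elements of $V_0$ are units.

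Put $\sigma_j=\sigma/((q-1)q^{(r-1)j})$. Newton polygons give the following three facts.
\begin{itemize}
\item $\varphi$ has $(q-1)q^{r-1}$ non-integral roots, all of valuation $-\sigma_1$.
\item If $-\sigma_1<v(u)<0$, then $v(\varphi(u))=q^{r-1}v(u)$.
\item If $-\sigma_1\le v(t)<0$, then $\varphi(u)=t$ has exactly $q^{r-1}$ solutions of valuation $v(t)/q^{r-1}$.
\end{itemize}
It follows that $V$ has no element with $-\sigma_e<v(u)<0$, and has exactly $(q-1)S$ elements of valuation $-\sigma_e$. Let $u$ be one of the latter. The elements of $V$ of valuation at least $-\sigma_e$ form an $\F_q$-space of size $qS$, which must be $V_0\oplus\F_qu$.

Since $\varphi^{e-1}(u)\notin V_0$ and $|V/V_0|=q^e$, the element $u$ generates $V/V_0$. So the splitting field is generated by the integral element $w=1/u$. If $f$ is the minimal polynomial of $w$, then the inverse different is contained in $f'(w)^{-1}\mathcal{O}[w]$.

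Every other conjugate of $w$ has the form $w'=1/u'$, with $u'\in(V_0\oplus\F_qu)\setminus V_0$, and
\[
w-w'=\frac{u'-u}{uu'} .
\]
This has valuation $2\sigma_e$ for the $S-1$ choices with $u'-u\in V_0\setminus\{0\}$. It has valuation $\sigma_e$ for the remaining $(q-2)S$ choices. Hence
\[
v(f'(w))\le\bigl(2(S-1)+(q-2)S\bigr)\sigma_e<qS\sigma_e=\frac{q\sigma}{q-1},
\]
as required.
\end{proof}

\end{document}
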